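# Reducing Set Disjointness to Truthful-in-Expectation Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a combinatorial auction with $n$ XOS bidders, polynomial communication suffices to reach a $1-(1-1/n)^n$ fraction of the optimal welfare when incentives are ignored. It has been open whether truthful-in-expectation mechanisms can do the same. We prove that they cannot, for any $n\ge2$. With two bidders and $m$ items, beating $2/3$ by a constant requires $2^{\Omega(m)}$ bits, while algorithms reach $3/4$. With many bidders the barrier falls below $0.597$, while algorithms reach $1-1/e\approx0.632$. The proof treats a truthful mechanism as a utilitarian solver over lotteries and makes it optimize low-priority objectives, one of which encodes set disjointness. The result also holds for approximately truthful mechanisms.

## 1 Introduction

In a combinatorial auction, $m$ items are divided among $n$ bidders so as to maximize the sum of their values. The valuations are too large to be communicated in full, and they are known only to bidders who may misreport them. An *algorithm* must overcome the first difficulty, and a *truthful mechanism* must overcome both. A central question of algorithmic mechanism design is whether the second task is harder than the first.

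**The Cost of Truthfulness.** For deterministic mechanisms it is harder, already with two XOS bidders (Assadi et al. 2020). Lotteries can change the answer. A mechanism is *truthful in expectation* if honesty maximizes each bidder's expected utility, whatever the valuations of the others. For general valuations, such mechanisms match the $\Theta(\sqrt m)$ approximation factor of algorithms (Lavi and Swamy 2011). To our knowledge, no communication lower bound has separated them from algorithms for any standard class of valuations.

This paper gives such a separation for XOS valuations.

**Contributions.** Define
$$\rho_n=1-\Big(1-\frac1n\Big)^n,\qquad \kappa_n=\Big(1-\frac1n\Big)^{n-1},\qquad \tau_n=\frac{\rho_n+\kappa_n/2}{1+\kappa_n}.$$
Algorithms achieve ratio $\rho_n$ with polynomial communication. We prove that a truthful-in-expectation mechanism needs $2^{\Omega(m)}$ bits to exceed $\tau_n$ by a constant.

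| Bidders | Algorithms achieve | Barrier for truthfulness in expectation |
|---|---|---|
| $2$ | $3/4$ | $2/3$ |
| $3$ | $19/27\approx0.704$ | $25/39\approx0.641$ |
| $n\to\infty$ | $1-1/e\approx0.632$ | $(2e-1)/(2e+2)\approx0.597$ |

The bound allows any number of rounds and arbitrary messages. It does not assume individual rationality, or that the protocol computes the payments.

Our argument resembles an idea of Hartman, Aumann, Hassidim and Segal-Halevi (2025): over lotteries, a solver for weighted utilitarian welfare is enough to optimize a prioritized sequence of objectives. Their loop adds one objective per round. Each round needs only a *shallow* guarantee, which compares the answer with a restricted set of lotteries.

We use a utilitarian solver to transfer hardness. A truthful mechanism is a utilitarian solver over the lotteries available to each bidder, so it must also optimize any secondary objective that we add to her valuation. We add these objectives in a loop, and compare each round only with a copy of the previous one. We prove the statements we need below.

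Two secondary objectives are used. The first forces a bidder's choice of clause to record any dependence of her bundle on a rival's values. The rival can then cheaply steer that choice among exponentially many possibilities. The second rewards the rival if his own bundle reveals a choice that he has guessed. Finding such a choice is a set disjointness problem. An efficient mechanism must therefore give up either comparing values or resolving conflicts, and each sacrifice costs welfare.

**Organization.** Sections 2 and 3 give the model, and Section 4 builds the hard profiles. Section 5 presents the main loop, whose hypotheses are proved in Sections 6–8. Section 9 bounds the welfare, and Section 10 proves the theorem. Section 11 gives its consequences, and Section 12 lists what remains open. Three routine proofs appear in the appendix.

### 1.1 Related Work

The ratio $\rho_n$ is achieved by rounding the configuration LP (Feige 2009; Dobzinski, Nisan and Schapira 2010). The latter paper also proves hardness by hiding a perfect partition among random ones, a device we reuse. Among truthful mechanisms, Dobzinski, Fu and Kleinberg (2010) obtain an $O(\log m/\log\log m)$ factor in expectation. Rubinstein and Singla (2026) obtain a universally truthful $O(\log\log m)$ factor for XOS bidders.

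The nearest earlier result is due to Assadi, Khandeparkar, Saxena and Weinberg (2020), building on Braverman, Mao and Weinberg (2018). They prove a barrier of $3/4-1/240$ for two XOS bidders. Their proof passes through the taxation-complexity theorem of Dobzinski (2016), which concerns deterministic mechanisms and does not cover truthfulness in expectation. Ron et al. (2024) give a deterministic separation for three bidders with another class of valuations. Qiu (2026) studies the stronger dominant-strategy requirement.

For truthfulness in expectation, Dughmi and Vondrák (2011), following Dobzinski (2011), prove strong lower bounds when only value queries are allowed. Hiding a hard problem in one bidder's menu, and accumulating gains over a sequence of valuations, both go back to those papers. Our value distribution is a version of the two-envelope puzzle (Nalebuff 1989), and Lemma 3.2 discretizes the envelope formula of Myerson (1981).

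## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and $x^+=\max(x,0)$. Products and functions of vectors are taken coordinatewise.

**Notation.** The items will be divided into zones. For vectors $f,g$ indexed by a zone $Y$ and a set of items $T$, let
$$f[T]=\frac1{|Y|}\sum_{j\in T\cap Y}f_j,\qquad \langle f,g\rangle=(fg)[Y],\qquad \|f\|^2=\langle f,f\rangle .$$

**Set Disjointness.** In *unique disjointness*, each of several parties holds a subset of $[N]$. Either the subsets are pairwise disjoint, or they all share one element and are otherwise pairwise disjoint. The parties must decide which case holds by writing on a blackboard.

**Theorem 2.1** (Bar-Yossef et al. 2004). *For any fixed number of parties, at least two, every randomized protocol for unique disjointness with error at most $1/3$ uses $\Omega(N)$ bits.*

Public coins are allowed, since they save only $O(\log N)$ bits (Newman 1991).

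## 3 Model and Definitions

Let $M$ be a set of $m$ items. A valuation is *XOS* if it is the maximum of finitely many nonnegative additive functions on $M$, called *clauses*. Bidder $i$ knows only her own valuation $v_i$.

### 3.1 Mechanisms

A *mechanism* is a public-coin blackboard protocol together with a payment rule. On a profile $v$, the protocol produces disjoint random bundles $T_1(v),\dots,T_n(v)$, and each bidder learns her bundle. Bidder $i$ has a finite expected payment $p_i(v)$.

The *cost* is the maximum, over profiles, of the expected number of bits written. The mechanism has *ratio* $\beta$ if $\mathbb E\sum_i v_i(T_i(v))\ge\beta\,\mathrm{OPT}(v)$ for every $v$.

**Definition 3.1.** A mechanism is *$\delta$-truthful* if, for all $i$, $v$ and $v_i'$,
$$\mathbb E\,v_i(T_i(v))-p_i(v)\ \ge\ \mathbb E\,v_i(T_i(v_i',v_{-i}))-p_i(v_i',v_{-i})-\delta\, v_i(M).$$
The case $\delta=0$ is truthfulness in expectation.

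### 3.2 The Mechanism as a Utilitarian Solver

Fix $v_{-i}$. The *menu* of bidder $i$ is the set of priced lotteries that she can obtain by some report. Definition 3.1 provides the following black box.

> **(I) Utilitarian Solver for a Menu**
>
> **Input:** An XOS valuation $u$, with any nonnegative scaling.
>
> **Output:** A sample from a menu lottery that maximizes expected value minus price, up to $\delta u(M)$.

For an integer $L$, define the *potential*
$$\Phi_i(v)=\frac1L\sum_{r=1}^L\mathbb E\,v_i\big(T_i(\tfrac rL v_i,v_{-i})\big)\in[0,v_i(M)].$$
The next lemma compares the solver's answer with one other lottery. It is the only place where truthfulness is used.

**Lemma 3.2** (Shallow comparison). *Suppose $\delta\le L^{-2}$. For any $v$ and $v_i'$, with $T=T_i(v_i',v_{-i})$,*
$$\Phi_i(v)-\Phi_i(v_i',v_{-i})\ \ge\ \mathbb E\,[v_i(T)-v_i'(T)]-\frac{3\,(v_i(M)+v_i'(M))}{L}.$$

*Proof.* Let $U(u)$ be the expected utility of bidder $i$ when she has and reports $u$. Let $g_r=\mathbb E\,u(T_i(\frac rLu,v_{-i}))$. Applying Definition 3.1 in both directions gives
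$$\frac{g_{r-1}}L-\delta u(M)\le U(\tfrac rLu)-U(\tfrac{r-1}Lu)\le\frac{g_r}L+\delta u(M).$$
Sum over $r\in[L]$. Since $0\le g_r\le u(M)$,
$$|U(u)-U(0)-\Phi_i(u,v_{-i})|\le 2u(M)/L .$$
Definition 3.1 also gives $U(v_i)-U(v_i')\ge\mathbb E[v_i(T)-v_i'(T)]-\delta v_i(M)$. Substituting the estimate for $u=v_i$ and $u=v_i'$ proves the lemma. ∎

## 4 The Hard Profiles

**Parameters.** Fix $n\ge2$, an integer $K\ge2$ and a large perfect cube $L$. Set
$$\theta=1/L,\qquad \varepsilon=L^{-2/3},\qquad w=\frac{\kappa_n}{n(n-1)}.$$
Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $n$ and $K$ throughout the proof. A size parameter $d$ tends to infinity with $n,K,L$ fixed, and $o(1)$ refers to this limit. We take $d$ large enough that every $o(1)$ term is at most $\theta$.

Let $N=\lceil2^{\alpha d}\rceil$, where $\alpha=\alpha(n,K,L)\in(0,1)$ is chosen in Section 8.

**Items.** Each pair $\{i,k\}$ of bidders has a zone $P_{ik}=P_{ki}$ of $d$ items, valued only by that pair. There is also one *shared zone* $Z$.

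**Values in the Pair Zones.** We use a distribution under which knowing one's own value is almost useless for allocating the item.

**Lemma 4.1.** *There is a symmetric, finitely supported distribution $\mu$ of positive rational pairs $(X,Y)$, depending only on $K$, with the following properties. The variable $Y$ is not a function of $X$, and for $h(x)=\mathbb E[Y\mid X=x]$,*
$$\mathbb E\max(X,Y)=2,\qquad \mathbb EX=1+1/K,\qquad \mathbb E(X-h(X))^+\le1/K .$$

Independently for each item of $P_{ik}$, draw the values of $i$ and $k$ from $\mu$. Call the resulting vectors $x_{ik}$ and $x_{ki}$, respectively, and put
$$\chi_{ik}=h(x_{ik})-x_{ki}.$$
This vector measures how far $k$'s values fall below what $i$ would expect.

**Slots.** Let $\Lambda=\{0\}\cup\{h(x)-y:(x,y)\in\operatorname{supp}\mu\}$. A *pattern* is a vector in $\Lambda^d$; in particular, $\chi_{ik}$ is a pattern. A *list* is a sequence of patterns in which any two members have inner product at most $\theta$.

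Each ordered pair $(i,k)$ has two *counters* $a_{ik},b_{ik}\in[L+1]$. Write $\mathbf c$ for the vector of all counters. A *slot* of bidder $i$ is a tuple $\sigma=(\sigma_k)_{k\ne i}$, where $\sigma_k$ is a list of length $a_{ik}$.

Each bidder has at most $B=|\Lambda|^{dn(L+1)}$ slots. She has at least $2^d\ge N$ slots, since one pattern can be arbitrary when all the others are zero.

**Colorings of the Shared Zone.** Let $Q=B^5$.

**Lemma 4.2.** *For some integer $C=C(n,K,L)$ and $|Z|=Cd$, there are colorings $f_1,\dots,f_Q:Z\to[n]$ with the following property. For any $r\le2n$ distinct indices and any $r$ prescribed colors, the fraction of items receiving those colors is within $\theta$ of $n^{-r}$.*

Fix such colorings. An *$(i,k)$-probe* is a vector on $Z$ of the form
$$\Big(\frac1n-\mathbf 1\{f_{q_k}=k\}\Big)\prod_{l\ne i,k}\mathbf 1\{f_{q_l}\ne l\},$$
where the indices $(q_l)_{l\neq i}$ are distinct. Its *head* is $q_k$.

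**Private Indices.** Bidder $i$ holds:

- a *key* $q_i(\sigma)\in[Q]$ for each of her slots $\sigma$;
- for each $k\ne i$, a sequence of $b_{ik}$ *guess tables for $k$*, each in $[Q]^{N\times B}$.

All keys and table entries are uniform and independent of one another and of the values.

**Valuations.** Bidder $i$ has one clause for every way of making the following choices.

1. Choose a slot $\sigma$, and let $A=\{j\in Z:f_{q_i(\sigma)}(j)=i\}$.
2. For each $k\ne i$, choose a possibly empty sublist of $\sigma_k$. Let $\psi_k$ be its sum.
3. For each $k\neq i$ and each guess table for $k$, choose at most one $(i,k)$-probe whose head appears in that table. Let $\psi_Z$ be the sum of all chosen probes.

The value of this clause on a bundle $T$ is
$$w\sum_{k\ne i}(x_{ik}+\varepsilon\psi_k)^+[T]\ +\ \big(\mathbf 1_A\,(1+\varepsilon\psi_Z)^+\big)[T].\tag{1}$$
The valuation $v_i$ is the maximum of these clauses, so it is XOS. Let $\mathcal D_{\mathbf c}$ be the resulting distribution. We regard a profile as including the values and indices that generated it.

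Call a profile *regular* if two conditions hold. First, all its keys and table entries are distinct. Second, for every $(i,k)$, the averages of $x_{ik}$, $\max(x_{ik},x_{ki})$ and $(x_{ik}-h(x_{ik}))^+$ over $P_{ik}$ are within $\theta$ of their expectations.

**Lemma 4.3.** *For every $\mathbf c$, the following hold.*

*(a) A profile is regular with probability $1-o(1)$. Always $v_i(M)=O(L)$, and $\mathbb E\,v_i(M)=O(1)$.*

*(b) In a regular profile, (1) is at most $w\sum_{k\ne i}x_{ik}[T]+\mathbf 1_A[T]+O(L^{-1/6})$.*

*(c) Take a clause of a regular profile and a vector $\varphi$ with entries $O(1)$. Adding $\varphi$ to $\psi_k$ increases (1) by at least $\varepsilon w\,\varphi[T]-O(\theta)$. Adding $\varphi$ to $\psi_Z$ increases (1) by at least $\varepsilon(\mathbf 1_A\varphi)[T]-O(\theta)$.*

## 5 Main Loop

In Sections 5–9, fix a mechanism that is $L^{-2}$-truthful and has cost at most $\sqrt N$. Write $\mathbb E_{\mathbf c}$ for expectation over $v\sim\mathcal D_{\mathbf c}$ and the truthful run on $v$.

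Consider an outcome $(T_1,\dots,T_n)$. The *active clause* of bidder $i$ is the first clause, in a fixed order of the choices above, that attains $v_i(T_i)$. Denote its slot by $\sigma^i$ and its subset of $Z$ by $A_i$.

**Definition 5.1.** Bidder $i$ *tracks* bidder $k$ if some pattern $\pi$ in the list $\sigma^i_k$ satisfies $\langle\pi,\chi_{ik}\rangle>\theta$.

To measure how far $i$'s bundle avoids $k$'s active set, define
$$\varphi_{ik}=\Big(\frac1n-\mathbf 1_{A_k}\Big)\prod_{l\ne i,k}(1-\mathbf 1_{A_l}),\qquad \lambda_{ik}=(\mathbf 1_{A_i}\varphi_{ik})[T_i].$$
In a regular profile, $\varphi_{ik}$ is an $(i,k)$-probe with head $q_k(\sigma^k)$.

**The Secondary Objectives.** These are
$$F_{ik}=\mathbf 1\{i\text{ does not track }k\}\,\big(\chi_{ik}[T_i]\big)^+,\qquad H_{ik}=\mathbf 1\{k\text{ tracks }i\}\,\lambda_{ik}^+ .$$
Both are nonnegative and $O(1)$. A round of the loop raises one counter, which gives the bidder one more objective of weight $\varepsilon$.

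> **(II) A Counter of Bidder $i$ that Rewards an Objective $R$**
>
> For every $\mathbf c$ with all entries in $[L]$, let $\mathbf c^+$ be obtained by raising this counter by one. Then
> $$\mathbb E_{\mathbf c^+}\Phi_i-\mathbb E_{\mathbf c}\Phi_i\ \ge\ \varepsilon w\,\mathbb E_{\mathbf c}R-O(\theta).$$

**Lemma 5.2.** *Suppose that $a_{ik}$ rewards $F_{ik}$ and $b_{ik}$ rewards $H_{ik}$, for all $i\ne k$. Then some $\mathbf c$ satisfies*
$$\sum_{i\ne k}\mathbb E_{\mathbf c}[F_{ik}+H_{ik}]=O(L^{-1/3}).$$

*Proof.* Fix all counters but one, and sum (II) as that counter runs from $1$ to $L$. The left side telescopes to $O(1)$ by Lemma 4.3(a). The average of $\mathbb E_{\mathbf c}R$ over these rounds is therefore $O(1/(\varepsilon L))=O(L^{-1/3})$.

Now choose all counters independently and uniformly from $[L]$. Each of the $2n(n-1)$ objectives has expectation $O(L^{-1/3})$, so some choice satisfies the claim. ∎

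## 6 Hiding a Match

Let $J$ be a set of at least two bidders. Let $\omega$ consist of the values and any auxiliary random variables, jointly independent of the private indices.

A *block system* assigns to each $i\in J$ and $t\in[N]$ a sequence of positions among $i$'s keys and table entries, called her block $t$. The assignment may depend on $\omega$. No position is used twice, and for each $t$ the blocks of all bidders in $J$ have the same length.

The *planted distribution* draws a profile from $\mathcal D_{\mathbf c}$ and an independent uniform $t^*\in[N]$. It then copies the contents of one bidder's block $t^*$ into block $t^*$ of the others in $J$. Planting does not change the marginal distribution of any single valuation.

**Lemma 6.1.** *For any block system, any bidder $i$ and any $s\in\{1/L,2/L,\dots,1\}$, planting changes the expectation of $v_i(T_i(sv_i,v_{-i}))$ by $o(1)$. Hence it changes the expected potential and the expected welfare by $o(1)$.*

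*Proof.* Let the bidders in $J$ hold an instance $(S_l)_{l\in J}$ of unique disjointness. With public coins, they permute $[N]$ uniformly and sample $\omega$ and all indices outside the blocks. For each $t$, they also sample independent uniform sequences $R_t$ and $(R_{l,t})_{l\in J}$ of the required length.

Bidder $l$ fills her block $t$ with $R_t$ if $t\in S_l$, and with $R_{l,t}$ otherwise. She now knows her valuation, and the valuations outside $J$ are public. Pairwise disjoint sets produce exactly $\mathcal D_{\mathbf c}$. Sets with a common element produce exactly the planted distribution.

The parties run the mechanism on $(sv_i,v_{-i})$. Bidder $i$ then announces a bit with mean $v_i(T_i)/V$, where $V=O(L)$ bounds all valuations.

Suppose the means in the two cases differ by $\zeta>0$. Then $O(\zeta^{-2})$ independent repetitions decide the instance with error at most $1/10$. Stopping at ten times the bound on the expected communication adds error at most $1/10$. Theorem 2.1 gives $\zeta^{-2}\sqrt N=\Omega(N)$, so $V\zeta=o(1)$. ∎

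## 7 Rewarding the First Objective

**Lemma 7.1.** *The counter $a_{ik}$ rewards $F_{ik}$.*

*Proof.* Draw $v\sim\mathcal D_{\mathbf c^+}$. Define a map $g$ from $i$'s slots under $\mathbf c$ to her slots under $\mathbf c^+$. If every pattern $\pi$ in $\sigma_k$ satisfies $\langle\pi,\chi_{ik}\rangle\le\theta$, then $g$ appends $\chi_{ik}$ to $\sigma_k$. Otherwise it appends the zero pattern. The result is a valid slot in both cases.

Let $v_i'$ have the same values and guess tables as $v_i$, with key $q_i(g(\sigma))$ in slot $\sigma$. The map $g$ is injective and depends only on the values. Hence $(v_i',v_{-i})\sim\mathcal D_{\mathbf c}$. The report $v_i'$ depends on $k$'s values, which is allowed because Lemma 3.2 holds for each fixed profile.

Run the mechanism on $(v_i',v_{-i})$. The active clause of $v_i'$ is also a clause of $v_i$, through the slot $g(\sigma^i)$. Thus $v_i(T_i)\ge v_i'(T_i)$.

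If $i$ does not track $k$, then $v_i$ also has the clause obtained by adding $\chi_{ik}$ to $\psi_k$. When the reported profile is regular, Lemma 4.3(c) shows that the better of the two clauses gives
$$v_i(T_i)-v_i'(T_i)\ge\varepsilon wF_{ik}-O(\theta).$$
Take expectations and apply Lemmas 3.2 and 4.3(a). ∎

## 8 Rewarding the Second Objective

**Lemma 8.1.** *If $\alpha$ is sufficiently small, then the counter $b_{ik}$ rewards $H_{ik}$.*

*Proof.* Under $\mathbf c^+$, bidder $i$ has one additional guess table $G$ for $k$. Index some of its columns by the slots of $k$.

**Step 1: Nearby reports.** Write $y=x_{ik}$. To *refresh* $y$, select each coordinate independently with probability $\theta$, and redraw it from $\mu$ conditioned on $k$'s value for that item. Given $x_{ki}$, this operation preserves the distribution of $y$ and is reversible.

Let $y^1,\dots,y^N$ be independent refreshings of $y$, and include them in $\omega$. Put
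$$\chi=h(x_{ki})-y,\qquad \chi^t=h(x_{ki})-y^t,\qquad \Delta^t=\chi^t-(1-\theta)\chi .$$
A redrawn coordinate of $\chi$ has mean zero given $x_{ki}$. Together with reversibility, this gives
$$\mathbb E[\Delta^t\mid x_{ki},y]=0,\qquad \mathbb E[\Delta^t\mid x_{ki},y^t]=\big(1-(1-\theta)^2\big)\chi^t.\tag{2}$$
Under either conditioning, the coordinates of $\Delta^t$ are independent and $O(1)$.

**Step 2: The blocks.** A slot $\sigma$ of $k$ *responds to $t$* if some pattern $\pi$ in $\sigma_i$ satisfies $\langle\pi,\Delta^t\rangle>\theta^2/2$. Let $C_t$ be the set of slots that respond to $t$ and to no other element of $[N]$. These sets are disjoint and are determined by $\omega$.

Take $J=\{i,k\}$. Block $t$ of bidder $k$ is $(q_k(\sigma))_{\sigma\in C_t}$, and block $t$ of bidder $i$ is $(G(t,\sigma))_{\sigma\in C_t}$. Draw $v$ from the planted version of $\mathcal D_{\mathbf c^+}$, copying from $k$ to $i$. Then
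$$G(t^*,\sigma)=q_k(\sigma)\qquad\text{for all }\sigma\in C_{t^*}.\tag{3}$$

Obtain $v_i'$ from $v_i$ by deleting $G$ and replacing $y$ with $y^{t^*}$. Planting altered only $G$, so $(v_i',v_{-i})\sim\mathcal D_{\mathbf c}$. Run the mechanism on this reported profile. Active clauses and tracking now refer to that run.

**Step 3: The report steers $k$.** We claim that
$$\Pr\big[k\text{ tracks }i\text{ and }\sigma^k\notin C_{t^*}\big]=o(1).\tag{4}$$
Condition on $t^*$, the reported profile and the coins of the run. This fixes $\sigma^k$. The indices in the reported profile are independent of $\omega$. So, by reversibility, $y$ is conditionally a refreshing of $y^{t^*}$, and the other $y^t$ are independent refreshings of $y$.

If $k$ tracks $i$, some pattern $\pi$ in $\sigma^k_i$ has $\langle\pi,\chi^{t^*}\rangle>\theta$. By (2), the conditional mean of $\langle\pi,\Delta^{t^*}\rangle$ exceeds $\theta^2$. Hoeffding's inequality shows that $\sigma^k$ responds to $t^*$, except with probability $e^{-\Omega(\theta^4d)}$.

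For $t\ne t^*$, condition also on $y$. Each of the at most $L$ patterns in $\sigma^k_i$ has inner product of mean zero with $\Delta^t$. Hence $\sigma^k$ responds to $t$ with probability at most $Le^{-\Omega(\theta^4d)}$.

The probability in (4) is therefore at most $NLe^{-\Omega(\theta^4d)}$. This is $o(1)$ for a sufficiently small $\alpha=\alpha(n,K,L)$.

**Step 4: The gain.** Make the choices of the active clause of $v_i'$ inside $v_i$, taking no probe from $G$. The only change in (1) is that $y$ replaces $y^{t^*}$. The value drops by at most $w\,|y-y^{t^*}|[P_{ik}]$, which has expectation $O(\theta)$.

Suppose the reported profile is regular and $\sigma^k\in C_{t^*}$. By (3), the head of the probe $\varphi_{ik}$ appears in $G$. So $v_i$ also has the clause in which this probe is added to $\psi_Z$. By Lemma 4.3(c), the addition gains at least $\varepsilon\lambda_{ik}-O(\theta)$.

Taking the better of the two clauses and using (4), we get
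$$\mathbb E\,[v_i(T_i)-v_i'(T_i)]\ \ge\ \varepsilon\,\mathbb E_{\mathbf c}H_{ik}-O(\theta).$$
By Lemmas 3.2 and 4.3(a), the expected potential under the planted distribution is at least
$$\mathbb E_{\mathbf c}\Phi_i+\varepsilon\,\mathbb E_{\mathbf c}H_{ik}-O(\theta).$$
By Lemma 6.1, that expected potential differs from $\mathbb E_{\mathbf c^+}\Phi_i$ by $o(1)$. Since $w\le1$, (II) follows. ∎

## 9 Bounding the Welfare

**Lemma 9.1.** *For every regular profile and every allocation,*
$$\sum_iv_i(T_i)\ \le\ \rho_n+\frac{\kappa_n}2+\frac1K+2\sum_{i\ne k}(F_{ik}+H_{ik})+O(L^{-1/6}).$$

*Proof.* For $S\subseteq Z$, write $|S|_Z=|S|/|Z|$. Let $E_i$ be the set of items that lie in $A_i$ and in no other active set. Let $E_{ik}$ be the set of items that lie in exactly $A_i$ and $A_k$. The active keys are distinct, so Lemma 4.2 gives
$$\Big|\bigcup_iA_i\Big|_Z=\rho_n\pm O(\theta),\qquad |E_i|_Z=\frac{\kappa_n}n\pm O(\theta),\qquad |E_{ik}|_Z=w\pm O(\theta).$$

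Put $z_i=|E_i\setminus T_i|_Z$ and $W_{ik}=x_{ik}[T_i]+x_{ki}[T_k]$. The items counted by $z_i$ contribute to no bidder's value. Lemma 4.3(b) therefore gives
$$\sum_iv_i(T_i)\le\rho_n+\sum_{\{i,k\}}\Big(wW_{ik}-\frac{z_i+z_k}{n-1}\Big)+O(L^{-1/6}).\tag{5}$$
We bound the term of each pair.

*Case 1: one of the two, say $i$, does not track the other.* Since $T_i$ and $T_k$ are disjoint,
$$W_{ik}\le x_{ki}[P_{ik}]+\big(x_{ik}-h(x_{ik})\big)[T_i]+\chi_{ik}[T_i]\le1+\frac2K+2\theta+F_{ik}.$$
The term is at most $w(1+2/K)+F_{ik}+O(\theta)$.

*Case 2: each tracks the other.* By the definition of $\lambda_{ik}$,
$$n\lambda_{ik}=|T_i\cap E_i|_Z-(n-1)\,|T_i\cap E_{ik}|_Z .$$
Add the same identity for $\lambda_{ki}$. Disjointness and $(n-1)w=\kappa_n/n$ give
$$n(\lambda_{ik}+\lambda_{ki})\ge\frac{2\kappa_n}n-z_i-z_k-\frac{\kappa_n}n-O(\theta).$$
Dividing by $n-1$ yields
$$\frac{z_i+z_k}{n-1}\ge w-2(H_{ik}+H_{ki})-O(\theta).$$
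Regularity gives $W_{ik}\le2+\theta$. The term is at most $w+2(H_{ik}+H_{ki})+O(\theta)$.

Substitute these bounds into (5), and use $\binom n2w=\kappa_n/2$ and $\kappa_n\le1$. ∎

## 10 The Main Result

**Theorem 10.1.** *For every $n\ge2$ and $\gamma>0$, there are $\delta,\eta>0$ such that the following holds for all sufficiently large $m$. Every $\delta$-truthful mechanism for $n$ XOS bidders and $m$ items with ratio at least $\tau_n+\gamma$ has cost at least $2^{\eta m}$. In particular, this holds for every truthful-in-expectation mechanism.*

*Proof.* Choose $K\ge\max(2,3/\gamma)$. Choose $L$ large enough that the error term in (6) below is at most $\gamma/3$, and set $\delta=L^{-2}$. Let $d$ be the largest integer with $(\binom n2+C)d\le m$, and make any leftover items worthless.

Suppose a $\delta$-truthful mechanism has ratio $\beta$ and cost at most $\sqrt N$.

By Lemmas 7.1 and 8.1, the counters reward their objectives. By Lemma 5.2, there is a $\mathbf c$ at which the objectives have total expectation $O(L^{-1/3})$.

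By Lemmas 9.1 and 4.3(a), the expected welfare under $\mathcal D_{\mathbf c}$ is at most
$$\rho_n+\frac{\kappa_n}2+\frac1K+O(L^{-1/6}).\tag{6}$$

Now take $J=[n]$, and let block $t$ of each bidder be the key of her $t$-th slot. By Lemma 6.1, the bound (6) also holds under the planted distribution.

In a planted profile, all bidders have a slot with the same key $q$. Give each $j\in Z$ to bidder $f_q(j)$, and give each item of a pair zone to the bidder with the higher value. Evaluate this allocation by the clauses of those slots with empty sublists and no probes. This shows that
$$\mathbb E\,\mathrm{OPT}\ \ge\ 1+2\binom n2w=1+\kappa_n .$$

Hence $\beta(1+\kappa_n)\le\rho_n+\kappa_n/2+2\gamma/3$, so $\beta<\tau_n+\gamma$. A mechanism with ratio at least $\tau_n+\gamma$ must therefore have cost above $\sqrt N\ge2^{\alpha d/2}$. Since $d$ grows linearly with $m$, the theorem follows. ∎

## 11 Applications

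### 11.1 Mechanisms versus Algorithms

A randomized algorithm achieves ratio $\rho_n$ for XOS bidders with communication polynomial in $n$, $m$ and the bit length of the values (Feige 2009; Dobzinski, Nisan and Schapira 2010). The clause weights in our construction are rationals with $O(\log m)$ bits. Since $\kappa_n\ge1/e$ and $\rho_n\ge1-1/e$,
$$\rho_n-\tau_n=\frac{\kappa_n}{1+\kappa_n}\Big(\rho_n-\frac12\Big)\ge\frac{1/2-1/e}{e+1}>0.035 .$$

**Corollary 11.1.** *For every fixed $n\ge2$, algorithms achieve ratio $\rho_n$ with polynomial communication, whereas truthful-in-expectation mechanisms need exponential communication to achieve $\rho_n-0.035$.*

### 11.2 Many Bidders

A mechanism for $n$ bidders yields one for any $n_0\le n$ bidders, by setting the other valuations to zero. Also, $\tau_n\to(2e-1)/(2e+2)<0.597$.

**Corollary 11.2.** *There are absolute constants $n_0,m_0$ and $\eta>0$ such that, for all $n\ge n_0$ and $m\ge m_0$, every truthful-in-expectation mechanism for XOS bidders with ratio $0.597$ has cost at least $2^{\eta m}$.*

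### 11.3 Demand Queries

The proof runs the mechanism only on the valuations of Section 4 and their multiples by $r/L$. On these, the answer to a value, demand or maximizing-clause query has polynomially many bits. A query mechanism is simulated by writing the answers on the blackboard.

**Corollary 11.3.** *For fixed $n\geq 2$ and $\gamma>0$, a truthful-in-expectation mechanism with ratio $\tau_n+\gamma$ needs exponentially many such queries.*

## 12 Conclusion and Future Work

For XOS bidders, lotteries do not remove the communication cost of truthfulness. This settles the separation question for every number of bidders, but it does not determine the size of the gap.

**The Optimal Ratio.** With two bidders, giving everything to a random bidder achieves $1/2$. The best ratio with polynomial communication therefore lies in $[1/2,2/3]$. With many bidders, Theorem 10.1 does not exclude a constant ratio.

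**Other Valuations.** The bound applies to subadditive bidders, but it gives no separation there, because algorithms are limited to ratio $1/2$. Our valuations need not be submodular, so that class also requires a new construction.

## Appendix A: The Value Distribution (Proof of Lemma 4.1)

Let $\nu=1/(2\sum_{r=1}^KK^{-r})$, and let $\xi_r=K^{r-1}/\nu$ for $0\le r\le K$. For each $r\in[K]$, give probability $\nu K^{-r}$ to each of the pairs $(\xi_r,\xi_{r-1})$ and $(\xi_{r-1},\xi_r)$. Given $X=\xi_1$, both $\xi_0$ and $\xi_2$ are possible values of $Y$.

For each of these $2K$ pairs, the probability times the larger value is $1/K$, and the probability times the smaller value is $1/K^2$. Hence $\mathbb E\max(X,Y)=2$ and $\mathbb EX=1+1/K$. Moreover,
$$\Pr[X=\xi_r]\,\big(\xi_r-h(\xi_r)\big)=\Big(\frac1K-\frac1{K^2}\Big)\big(\mathbf 1\{r\ge1\}-\mathbf 1\{r\le K-1\}\big).$$
This is positive only for $r=K$, where it is at most $1/K$. ∎

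## Appendix B: The Colorings (Proof of Lemma 4.2)

Choose all colors independently and uniformly. There are at most $2n(nQ)^{2n}$ conditions. By Hoeffding's inequality, each fails with probability at most $2e^{-2\theta^2Cd}$. Since $\log Q$ is linear in $d$, the union bound is below one for a sufficiently large $C=C(n,K,L)$. ∎

## Appendix C: The Perturbations (Proof of Lemma 4.3)

We first show that every clause of a regular profile satisfies
$$\|\psi_k\|^2=O(L)\qquad\text{and}\qquad\|\psi_Z\|^2=O(L).\tag{7}$$

The vector $\psi_k$ is a sum of at most $L+1$ bounded patterns with pairwise inner products at most $\theta$. This gives the first bound.

The vector $\psi_Z$ is a sum of $O(L)$ probes with entries in $[-1,1]$, and their heads are distinct by regularity. Take two of them, $\varphi$ and $\varphi'$, and suppose the head of $\varphi$ is not an index of $\varphi'$. Then this head occurs in exactly one factor of $\varphi\varphi'$, and that factor has mean zero under a uniform color. At most $2n$ colorings are involved, so Lemma 4.2 gives $|\langle\varphi,\varphi'\rangle|=O(\theta)$.

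For each $\varphi'$, at most $n-1$ of the probes have a head among its indices. Thus $\|\psi_Z\|^2=O(L)+O(\theta L^2)=O(L)$, which proves (7).

*Part (b).* By Cauchy–Schwarz and (7), each perturbation changes (1) by at most $O(\varepsilon\sqrt L)=O(L^{-1/6})$.

*Part (a).* A profile contains $O(LB^2)$ random indices, so two of them coincide with probability $O(L^2B^4/Q)=o(1)$. The conditions on averages hold with probability $1-o(1)$ by the law of large numbers. All perturbations have entries $O(L)$, so $v_i(M)=O(L)$ always. Part (b) gives $v_i(M)=O(1)$ on regular profiles, and hence $\mathbb E\,v_i(M)=O(1)$.

*Part (c).* For all real numbers $u$ and $\phi$,
$$(u+\varepsilon\phi)^+\ge u^++\varepsilon\phi-\varepsilon|\phi|\,\mathbf 1\{u<0\}.$$
Apply this to each coordinate of $x_{ik}+\varepsilon\psi_k$ or of $1+\varepsilon\psi_Z$. The unperturbed entries are bounded below by a positive constant depending only on $K$. By (7) and Markov's inequality, only an $O(\varepsilon^2L)$ fraction of the coordinates are negative. The total error is therefore $O(\varepsilon^3L)=O(\theta)$. ∎
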